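# Every quantum nilpotent algebra is a quantum cluster algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goodearl and Yakimov proved that a *symmetric* quantum nilpotent algebra satisfying two conditions on its scalars is a quantum cluster algebra, equal to its upper cluster algebra. We prove this for every quantum nilpotent algebra. We also show that the cluster structure depends only on the algebra and its torus action, which answers a question of Goodearl and Yakimov. The existence theorem holds for all Poisson nilpotent algebras as well.

## 1. Introduction

Let $K$ be a field. A *quantum nilpotent algebra*, or CGL extension, is an iterated Ore extension
$$R=K[x_1][x_2;\sigma_2,\delta_2]\cdots[x_N;\sigma_N,\delta_N]$$
with a rational action of a torus $H$ by automorphisms, subject to the following conditions. Here $R_k$ is the subalgebra generated by $x_1,\dots,x_k$, and $\delta_1=0$.

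- Each $x_k$ is an $H$-eigenvector.
- Each $\delta_k$ is locally nilpotent on $R_{k-1}$.
- Some $h_k\in H$ acts on $R_{k-1}$ as $\sigma_k$, and $h_kx_k=\lambda_kx_k$ with $\lambda_k$ not a root of unity.

Write $h_kx_l=\lambda_{kl}x_l$ for $l<k$. An element of a domain is *prime* if it is nonzero, normal, and the quotient by it is a domain. By [GY2, Theorem 4.3], $R_k$ has, up to a scalar, exactly one prime $H$-eigenvector $y_k$ outside $R_{k-1}$. If $\delta_k=0$, then $y_k=x_k$. Otherwise $y_k\in y_{p(k)}x_k+R_{k-1}$ for an index $p(k)<k$.

### Previous results

The presentation is *symmetric* if the axioms also hold with the generators in reverse order. The main theorem of [GY1], proved in [GY3], says that a symmetric $R$ is a quantum cluster algebra and equals its upper cluster algebra, under two conditions:

- **(A)** $K$ contains square roots of the $\lambda_{kl}$ that generate a group with no element of order 2.
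- **(B)** A commensurability condition, which forces any two $\lambda_k$ with $\delta_k\ne0$ to have a common positive power.

The symmetric Poisson case is treated in [GY4]. Yakimov [Y] constructed maximal green sequences in both symmetric settings.

Without symmetry, the strongest result I know is due to Liu, Lu and Mi [LLM, Theorem A]. They show that a suitably normalized *Poisson* nilpotent algebra is an *upper* cluster algebra, provided that the $\lambda_k$ with $\delta_k\neq0$ have rational ratios. Their theorem does not give equality with the cluster algebra.

### New results

Choose a homomorphism $\varphi:K^\times\to\mathbb Q$ with all $\varphi(\lambda_k)\ne0$. One exists because the $\lambda_k$ are nonzero in $K^\times\otimes\mathbb Q$. Frozen variables are never inverted.

The usual definition of a quantum seed involves square roots. Section 2 gives a form of the definition that does not.

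**Theorem A.** *Let $R$ be any quantum nilpotent algebra over any field.*

1. *There is a seed, in the sense of Section 2, with cluster $(y_1,\dots,y_N)$ and exchangeable set $\{p(k):\delta_k\ne0\}$, whose cluster algebra and upper cluster algebra both equal $R$.*
2. *Every $x_k$ is a cluster variable up to a scalar, and the exchange matrix has a reddening sequence.*
3. *If* (A) *holds, then after rescaling the $y_k$ this is a quantum seed in the usual sense of* [GY3]*, with the usual mutations. If $R$ is also symmetric and satisfies* (B)*, it is the Goodearl–Yakimov seed for a suitable $\varphi$.*

Thus symmetry and (B) can be deleted from the theorem that $R$ is a quantum cluster algebra. Condition (A) serves only to normalize scalars.

**Theorem B.** *Suppose $R$ has two presentations as a quantum nilpotent algebra with the same action of $H$. For $\varphi$ suitable for both, the two seeds of Theorem A are mutation equivalent, up to rescaling and reindexing. Changing $\varphi$ only negates the columns belonging to some connected components of the exchange matrix. In particular, the set of clusters depends only on $R$ and the action of $H$.*

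Up to this choice of signs, Theorem B confirms the expectation stated after Question 1 in [GY1].

**Theorem C.** *Every Poisson nilpotent algebra over a field of characteristic $0$ is a cluster algebra and equals its upper cluster algebra. All clusters are log-canonical, and every generator $x_k$ is a cluster variable up to a scalar.*

**Example.** Let $q$ be a non-root of unity and $m\ge1$. Consider the relations
$$x_2x_1=q^{-1}x_1x_2+1,\qquad x_3x_1=qx_1x_3,\qquad x_3x_2=q^{-1}x_2x_3+x_1^{m-1}.$$
Let $H=K^\times$ act with weights $1,-1,m$. Then $\lambda_2=q$ and $\lambda_3=q^m$, and the presentation is not symmetric for $m\geq2$. For $\varphi(q)>0$, the exchange matrix has columns $(0,-1,0)^T$ and $(m,0,-1)^T$. It has infinite type for $m\ge4$.

### Method

We adjoin one generator at a time. The key fact is that a locally nilpotent skew derivation is the twisted commutator with a *single Laurent monomial*, once the seed is optimized, in the sense of [GHKK], for a certain frozen variable. Unfreezing that variable and mutating once produces the new generator. Reddening sequences ensure that the required seeds continue to exist.

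The external inputs from cluster theory are sign coherence and tropical duality, stated in Section 3.

## 2. Seeds without square roots

Let $F$ be a division $K$-algebra, and write $u\doteq v$ if $u\in K^\times v$. A *cluster* is a tuple $y=(y_1,\dots,y_n)$ in $F^\times$ with $y_iy_j\doteq y_jy_i$, such that the ordered products $y^a$, $a\in\mathbb Z^n$, form a basis of a quantum torus $T$ with $\operatorname{Fract}T=F$. We identify clusters that differ by rescaling. A *monomial with exponent $a$* is an element of $K^\times y^a$.

A *seed* $t$ consists of a cluster, a set $\mathrm{ex}\subseteq[1,n]$, and monomials $X_k$ for $k\in\mathrm{ex}$, such that
$$X_ky_i=y_iX_k\ \ (i\ne k),\qquad X_ky_k=q_ky_kX_k,\qquad \varphi(q_k)>0. \tag{1}$$
The scalar factor of $X_k$ is part of the data. Indices outside $\mathrm{ex}$ are *frozen*.

The exponents $b_k=(b_{ik})_i$ of the $X_k$ are the columns of the exchange matrix $\widetilde B$. By (1), they are linearly independent, $b_{kk}=0$, and $q_k^{b_{kj}}=q_j^{-b_{jk}}$. So the $\mathrm{ex}\times\mathrm{ex}$ part $B$ is skew-symmetrized by the numbers $\varphi(q_k)$.

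### Mutation

We follow the approach of Fock and Goncharov [FG]. Fix $k\in\mathrm{ex}$, and put $X=X_k$ and $q=q_k$. Let $D$ be the span of the monomials of $y_k$-degree $0$. Since $X$ is central in $D$, for $\epsilon=\pm1$ there is an automorphism $\alpha_\epsilon$ of $F$ that fixes $D$ and sends $y_k^{-1}$ to $y_k^{-1}(1+X^\epsilon)$.

Define $\mu_kt$ by $y_i'=y_i$ for $i\ne k$, and
$$y_k'\doteq y^{-e_k+[-b_k]_+}(1+X),\qquad X_k'=q^{-1}X^{-1},\qquad X_j'=\alpha_\epsilon(X_j)\quad(j\ne k,\ \epsilon b_{jk}\ge0).$$
Explicitly,
$$X_j'=\begin{cases}X_j\prod_{a=0}^{m-1}(1+q^{-a}X),& b_{kj}=-m\le0,\\[2pt] X_j\prod_{a=1}^{m}(1+q^{-a}X^{-1})^{-1},& b_{kj}=m\ge0.\end{cases}\tag{2}$$

Let $E_\epsilon\in GL_n(\mathbb Z)$ fix $e_i$ for $i\ne k$ and send $e_k$ to $-e_k+[-\epsilon b_k]_+$. For either sign, $y_i'\doteq\alpha_\epsilon(y^{E_\epsilon e_i})$. So $y'$ is a cluster, and $\alpha_\epsilon$ maps the monomials of $y$ onto those of $y'$.

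If $\epsilon b_{jk}\ge0$, the $j$th coordinate of $E_\epsilon e_k$ vanishes. Hence (1) holds in $\mu_kt$, with the same scalars $q_j$. The new columns are $-b_k$ and $E_\epsilon^{-1}b_j$, which is ordinary matrix mutation. Substitution in the formulas gives $\mu_k\mu_kt=t$.

Inverting all the $X_k$ gives the *opposite* seed. It is a seed for $-\varphi$, with matrix $-\widetilde B$. This operation commutes with mutation.

Let $T^+(t)\subseteq T(t)$ be spanned by the monomials with nonnegative frozen exponents. For a mutation class $\mathcal S$, the *cluster algebra* $\mathcal A(\mathcal S)$ is generated by all variables of all its clusters. The *upper cluster algebra* is $\mathcal U(\mathcal S)=\bigcap_{t\in\mathcal S}T^+(t)$.

### Comparison with the usual definition

A quantum seed in [BZ, GY3] has a toric frame $M$, with $M(a)M(b)=\omega(a,b)M(a+b)$ for an alternating bicharacter $\omega$. Compatibility means that $\omega(b_k,e_i)=1$ for $i\ne k$, and that $\nu_k=\omega(b_k,e_k)$ is not a root of unity. If all $\varphi(\nu_k)>0$, we obtain a seed in our sense by setting
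$$y_i=M(e_i),\qquad q_k=\nu_k^2,\qquad X_k=\nu_k^{-1}M(b_k).\tag{3}$$

The frame $M'=\alpha_\epsilon ME_\epsilon$ has bicharacter $\omega(E_\epsilon\,\cdot,E_\epsilon\,\cdot)$, and
$$M'(e_k)=M(-e_k+[b_k]_+)+M(-e_k+[-b_k]_+).$$
So it is the usual mutated frame, and $X_j'=\nu_j^{-1}M'(b_j')$ for all $j$. Thus (3) commutes with mutation and preserves both $\mathcal A$ and $\mathcal U$.

### The Laurent phenomenon

Put $P_{k,m}=\prod_{a=0}^{m-1}(1+q_k^{-a}X_k)$. We have $T(\mu_kt)=\bigoplus_a\alpha_+(y_k^a)D$. For $a\ge0$ the summand contains $y_k^aD$. For $a=-m<0$ it equals $y_k^{-m}DP_{k,m}$. This gives the following criterion.

> **(Div)** An element of $T(t)$ lies in $T(\mu_kt)$ if and only if, for each $m>0$, its component of $y_k$-degree $-m$ lies in $T(t)P_{k,m}$.

The next lemma is known for the usual seeds [BZ, GY3]. We prove it for ours.

**Lemma 1.** *The algebra $\mathcal L=T(t)\cap\bigcap_kT(\mu_kt)$ does not depend on $t\in\mathcal S$. For $f$ frozen, neither does the lowest $y_f$-degree of an element of $\mathcal L$. Consequently $\mathcal U=T^+(t)\cap\mathcal L$ for every $t$, and $\mathcal A\subseteq\mathcal U$.*

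*Proof.* Let $u\in\mathcal L(t)$ and $j\ne k$. By involutivity, the first claim follows once we show $u\in T(\mu_j\mu_kt)$.

Choose $\epsilon$ with $\epsilon b_{jk}\ge0$. Put $v=\alpha_\epsilon^{-1}(u)\in T$ and $O=T\cap T(\mu_jt)$. The $y_j$-degree is detected by conjugation by $X_j$, so (Div) gives $\alpha_\epsilon(O)=T(\mu_kt)\cap T(\mu_j\mu_kt)$. It therefore suffices to show $v\in O$.

Suppose $b_{jk}\ne0$. Complete $T$ to the ring $\overline T$ of series whose $y_j$-degrees are bounded below. By (Div), $O$ is a graded subring containing all components of nonnegative degree. Its closure $\overline O$ satisfies $\overline O\cap T=O$. Since $q_k$ is not a root of unity, the equation
$$\Psi(X_k)=(1+X_k^\epsilon)\Psi(q_k^{-1}X_k)$$
has a solution $\Psi\in1+X_k^\epsilon K[[X_k^\epsilon]]$. This is a unit of $\overline O$. Checking on generators shows that $\alpha_\epsilon(w)$ expands as $\Psi^{-1}w\Psi$ for $w\in T$. Hence $v=\Psi u\Psi^{-1}\in\overline O\cap T=O$.

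Suppose $b_{jk}=0$. Let $u_0,v_0$ be the components of $u,v$ of a given $(y_j,y_k)$-bidegree. Then $u_0Q(X_k)=v_0Q'(X_k)$ for some nonzero Laurent polynomials $Q,Q'$. The torus $T$ is a free right module over the commutative Laurent ring $K[X_j^{\pm1},X_k^{\pm1}]$, in which $P_{j,m}$ and $Q'(X_k)$ are coprime. So $u_0\in TP_{j,m}$ implies $v_0\in TP_{j,m}$, and again $v\in O$.

For the second claim, write a $y_k$-homogeneous component of $u$ as $y_k^aw=(y_k')^{-a}w'$ with $w,w'\in D$. One of $w,w'$ is the other multiplied by binomials with exponents $[b_k]_+$ and $[-b_k]_+$. Each such binomial has lowest $y_f$-degree $0$.

The description of $\mathcal U$ follows. Finally, each $y_i$ lies in $T^+(t)\cap\mathcal L$ by (Div). ∎

## 3. Rows and reddening sequences

Let $B$ be skew-symmetrizable. A row $r$ appended below $B$ mutates by
$$r_k'=-r_k,\qquad r_j'=r_j+[\epsilon b_{kj}]_+r_k\quad(j\neq k,\ \epsilon r_k\ge0).\tag{4}$$
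We say $r$ *can be made* $\ge0$ if some sequence of mutations makes all its entries nonnegative, and similarly for $\le0$.

For a word $w$, read from left to right, let $C(B,w)$ be the result of mutating an appended identity matrix along $w$. Write $w^{-1}$ for the reversed word. We use two published theorems.

- **Sign coherence** [GHKK, Corollary 5.5]. Each column of $C(B,w)$ is $\ge0$ or $\le0$.
- **Duality** [NZ, Theorem 1.2]. $C(B,w)^{-1}=C(-\mu_wB,w^{-1})$.

By sign coherence and (4), each mutation acts on $C$ by column operations of determinant $-1$. For the same reason, a row $r\ge0$ mutates along $w$ to $rC(B,w)$.

The word $w$ is *reddening* if $C(B,w)\le0$. The following facts are essentially known; see [Mu, CL, CGY]. We include short proofs.

**Lemma 2.** *Let $I$ be a set of indices and $B_I$ the corresponding principal submatrix.*

(a) *If $w$ is reddening, then $-C(B,w)$ is a permutation matrix. Moreover, $-B$ and all mutations of $B$ have reddening sequences, and a row can be made $\ge0$ if and only if it can be made $\le0$.*

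(b) *Suppose $I$ omits only one index $p$. If $B_I$ has a reddening sequence and the row $(b_{pi})_{i\in I}$ can be made $\ge0$ for $B_I$, then $B$ has a reddening sequence.*

(c) *For every $w$ there is a word $v$ with letters in $I$ such that the columns of $C(B,wv)$ indexed by $I$ are $\ge0$.*

(d) *If $r$ can be made $\ge0$ for $B$, then $r|_I$ can be made $\ge0$ for $B_I$. If $B$ has a reddening sequence, so does $B_I$.*

*Proof.* (a) Put $C=C(B,w)$. By duality, each column of $C^{-1}$ has a single sign. Since $C\le0$ and $CC^{-1}=1$, we get $C^{-1}\le0$. So $-C$ is a permutation matrix, and $w^{-1}$ is reddening for $-\mu_wB$.

Let row $i$ of $C$ be $-e_{\pi(i)}$, and put $C'=C(\mu_kB,\,k\,w\,\pi(k))$. By (4), $C'$ and $C$ agree outside row $k$. By sign coherence, all columns of $C'$ other than $\pi(k)$ are $\le0$. Since $\det C'=\det C$, we have $C'_{k,\pi(k)}=-1$. Thus $C'\le0$. This proves mutation invariance, and hence the claim for $-B$.

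For a row $r\geq0$, apply a reddening sequence of the current matrix. For $r\le0$, apply one of its negative.

(b) By (a), we may assume $r=(b_{pi})_{i\in I}\ge0$. Mutate along a reddening sequence of $B_I$. Row $p$ of the $C$-matrix stays $e_p$. At each step $r$ has become $rC_I$, so the current $b_{pk}$ weakly has the sign of column $k$, and $b_{kp}$ has the opposite sign. By (4), column $p$ therefore stays $e_p$. At the end all $b_{pi}\le0$, so mutation at $p$ negates column $p$ and changes no other column.

(c) Induct on the length of $w$, the empty word being trivial. Write $w=jw_1$, and choose $v$ for $(\mu_jB,w_1)$. The matrices $C(B,wv)$ and $C(\mu_jB,w_1v)$ agree outside row $j$. So every $I$-column of $C(B,wv)$ with a nonzero entry outside row $j$ is $\ge0$.

By invertibility, at most one column is supported in row $j$. If that column is negative and has index $i\in I$, append $i$ to $v$. This negates the column and changes only row $j$, so the other $I$-columns stay $\ge0$.

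(d) Write $B=\mu_wB_0$, with $r$ the image of a row $r_0\ge0$. Choose $v$ by (c). Along $v$, the row $r$ becomes $r_0C(B_0,wv)$, which is $\ge0$ on $I$. Restriction to $I$ commutes with mutations in $I$, which proves the first claim.

If $B$ has a reddening sequence, then by (a) the first claim applies to $r=(-1,\dots,-1)$. So $(1,\dots,1)C(-B_I,v)\le0$ for some $v$. By sign coherence, $v$ is reddening for $-B_I$. Now use (a). ∎

## 4. Locally nilpotent skew derivations

For an automorphism $\sigma$, put $\operatorname{ad}_\sigma(d)(a)=da-\sigma(a)d$.

**Lemma 3.** *Let $\delta$ be a $\sigma$-derivation of a domain $A$ with $\sigma\delta=\lambda\delta\sigma$, where $\lambda$ is not a root of unity. Let $r\in A$ satisfy $\sigma(r)=\lambda r$. If $\delta$ and $\delta'=\delta+\operatorname{ad}_\sigma(r)$ are both locally nilpotent, then $r=0$.*

*Proof.* Put $\deg a=\max\{j:\delta^ja\ne0\}$. The $q$-Leibniz rule gives $\deg ab=\deg a+\deg b$, because the Gaussian binomial coefficients do not vanish. Also, $\sigma$ preserves degree.

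Suppose $r\ne0$. Then $\delta'$ raises degree by at most $\deg r$, and $\delta'(r^j)=(1-\lambda^j)r^{j+1}+\delta(r^j)$. By induction,
$$(\delta')^j(r)=\prod_{i=1}^j(1-\lambda^i)\,r^{j+1}+\text{terms of lower degree}.$$
This is never zero, a contradiction. ∎

Let $H$ act on $F$. Call a mutation class $\mathcal S$ *homogeneous* if, in one of its seeds,

- the $y_i$ are $H$-eigenvectors and the $X_k$ are $H$-fixed;
- every central $H$-fixed monomial is a scalar.

These conditions then hold in every seed. The first is preserved by the mutation formulas. For the second, (1) shows that a central monomial involves only frozen variables.

Let $A=\mathcal U(\mathcal S)$, and let $\sigma$ be the action of some $h\in H$. A locally nilpotent $\sigma$-derivation $\delta$ of $A$ is *admissible* of weight $\chi$ if $\gamma\delta\gamma^{-1}=\chi(\gamma)\delta$ for all $\gamma\in H$, and $\lambda=\chi(h)$ satisfies $\varphi(\lambda)>0$.

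**Proposition 4.** *Let $\mathcal S$ be homogeneous and $\delta$ admissible.*

(i) *There is a unique $d\in F$ of weight $\chi$ with $\delta=\operatorname{ad}_\sigma(d)$. It lies in every $T(t)$. If $\delta\ne0$, then $d\notin A$.*

(ii) *Suppose $\delta\ne0$. There is a frozen index $p$ with the following property. In every seed $t$, the element $d$ has exactly one term $m_t$ outside $T^+(t)$. Its exponent $g$ has $g_p=-1$ and $g_f\ge0$ for all other frozen $f$. For every monomial $u$ with exponent $a$, and every $k\in\mathrm{ex}$,*
$$\sigma(u)m_t=\lambda^{-a_p}m_tu,\qquad q_k^{g_k}=\lambda^{-b_{pk}}.\tag{5}$$

(iii) *If row $p$ of $\widetilde B(t)$ is $\le0$, then $d=m_t=y_p^{-1}c$. Here $c$ is a monomial with nonnegative exponents that does not involve $y_p$.*

For the initial cluster of a Poisson nilpotent algebra, the analogue of $m_t$ appears in [LLM].

*Proof.* (i) Extend $\delta$ to $F$. Since $\delta(y_i)\in A$ and $\delta(y_i^{-1})=-\sigma(y_i)^{-1}\delta(y_i)y_i^{-1}$, it preserves $T=T(t)$ and $T^+=T^+(t)$.

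Using the $\mathbb Z^n$-grading, write $\delta$ as a finite sum of nonzero homogeneous $\sigma$-derivations $\delta_g$. Each preserves $T^+$, and each $y^g$ that occurs has weight $\chi$. For a monomial $u$ with exponent $a$, define scalars by
$$\delta_g(u)=\beta(a)y^gu,\qquad \sigma(u)y^g=\rho_g(a)y^gu.$$
Then $\rho_g$ is a character with $\rho_g(g)=\lambda$.

The Leibniz rule gives $\beta(a+b)=\beta(a)+\rho_g(a)\beta(b)$. By symmetry in $a$ and $b$,
$$\beta(a)(1-\rho_g(b))=\beta(b)(1-\rho_g(a)).$$
Taking $b=g$ shows that $\beta$ is a multiple of $1-\rho_g$. That is, $\delta_g$ is a multiple of $\operatorname{ad}_\sigma(y^g)$. Summing gives $d\in T$.

If $r$ has weight $\chi$, then $\operatorname{ad}_\sigma(r)(r)=(1-\lambda)r^2$. So $d$ is unique, and therefore independent of $t$. If $d\in A$, then Lemma 3 with $r=-d$ gives $d=0$.

(ii) By (i) and Lemma 1, there is a frozen $p$ such that, in every seed, $d$ has a term with exponent $g$ and $g_p<0$.

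For $i\ne p$, the condition $\delta_g(y_i)\in T^+$ forces $\rho_g(e_i)=1$. Then $\rho_g(e_p)^{g_p}=\lambda\neq1$, so $\delta_g(y_p)\doteq y^gy_p$. This lies in $T^+$, so $g_p=-1$ and the other frozen exponents are nonnegative. Hence $\rho_g(a)=\lambda^{-a_p}$, which is the first formula in (5). Taking $u=X_k$ gives the second.

Let $g'$ be the exponent of another term outside $T^+$, with corresponding index $p'$. The definition of $\rho$ gives $\rho_g(g')\rho_{g'}(g)=\lambda^2$. So $g'_p+g_{p'}=-2$, which forces $p'=p$. Then $\rho_g=\rho_{g'}$, so $y^{g-g'}$ is central and $H$-fixed. Hence $g=g'$.

(iii) Applying $\varphi$ to (5) gives $g_k\ge0$ for $k\in\mathrm{ex}$. So $m_t=y_p^{-1}c$ with $c$ as stated. Since $c\in A$ and $p$ is frozen, $m_t\in\mathcal L$. Hence
$$r=d-m_t\in\mathcal L\cap T^+=A.$$
It follows that $\operatorname{ad}_\sigma(m_t)=\delta-\operatorname{ad}_\sigma(r)$ preserves $A$. By (5), it sends a monomial $u$ to $(1-\lambda^{-a_p})m_tu$, so it is locally nilpotent on $T^+$. Lemma 3 gives $r=0$. ∎

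## 5. Adjoining a generator

Call $\mathcal S$ *good* if it is homogeneous, $B$ has a reddening sequence, and each frozen row of $\widetilde B$ can be made $\ge0$. Different rows may need different seeds. By Lemma 2(a), each frozen row can then also be made $\le0$, and the opposite class is good.

Let $A=\mathcal U(\mathcal S)$ with $\mathcal S$ homogeneous, and let $\delta$ be admissible. Put $R=A[x;\sigma,\delta]$, where $x$ has weight $\chi$. As in Cauchon's deletion of derivations [Ca], we remove $\delta$ by a change of variable. The element $z=x-d$ satisfies $za=\sigma(a)z$ for all $a\in F$.

For $t\in\mathcal S$, define a seed $\hat t$ in $\operatorname{Fract}R$. Keep all the $y_i$ and $X_k$, and add a frozen variable:

- If $\delta=0$, put $y_{n+1}=z=x$.
- If $\delta\ne0$, put $y_{n+1}=y_pz$. Make $p$ exchangeable, with $X_p=z^{-1}m_t$ and $q_p=\lambda$.

We check (1). The old $X_k$ are $H$-fixed, so they commute with $z$ and hence with $y_{n+1}$. By (5), conjugation by $X_p$ multiplies $y_p$ by $\lambda$ and fixes the other $y_i$ with $i\le n$. It multiplies $z$ by $\lambda^{-1}$, so it fixes $y_{n+1}$.

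The class of $\hat t$ is homogeneous. Indeed, suppose $uz^j$ is central and $H$-fixed, with $u$ a monomial of $t$. Commutation with $z$ gives $\sigma(u)=u$. Invariance under $h$ then gives $j=0$, so $u$ is a scalar.

**Proposition 5.** *If $\mathcal S$ is good, all the seeds $\hat t$ lie in one mutation class $\widehat{\mathcal S}$. This class is good, has $x$ as a cluster variable, and satisfies $\mathcal U(\widehat{\mathcal S})=R$.*

*Proof.* If $\delta=0$, the new row is zero and $T^+(\hat t)=T^+(t)[x;\sigma]$, so all claims are immediate.

Assume $\delta\ne0$. Choose $t_0$ in which row $p$ is $\le0$, and let $\widehat{\mathcal S}$ be the class of $\hat t_0$. By Proposition 4(iii), $X_p\doteq y_{n+1}^{-1}c$ in this seed. Mutation at $p$ therefore gives
$$y_p'\doteq y_p^{-1}y_{n+1}(1+X_p)=z+d=x.$$

*Every $\hat t$ lies in $\widehat{\mathcal S}$.* Apply to $\hat t_0$ a mutation sequence leading from $t_0$ to $t$. The result agrees with $\hat t$, except possibly in its element $X_p^*$. By (1) and homogeneity, $X_p^*=\kappa z^{-1}m_t$ for some scalar $\kappa$.

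The component of $x$ of $y_p$-degree $-1$ is $z(1+z^{-1}m_t)$. By Lemma 1 and (Div), it is right divisible by $1+X_p^*$. Hence $\kappa=1$.

*The upper algebra is $R$.* By Lemma 1 and (Div), $\mathcal U(\widehat{\mathcal S})$ contains $A$ and $x$. Conversely, let $0\ne u\in\mathcal U(\widehat{\mathcal S})$. Since $u\in T^+(\hat t)$ for every $t$, we can write
$$u=\sum_{j=0}^\ell u_jz^j,\qquad u_\ell\ne0,\qquad u_j\in\bigcap_{t\in\mathcal S}T^+(t)[y_p^{-1}].$$

In the cluster of $\hat t$, the $y_{n+1}$-degrees of $u$ lie in $[0,\ell]$. Since $X_p$ has $y_{n+1}$-degree $-1$, the highest and lowest $y_{n+1}$-degrees of a nonzero multiple of $P_{p,m}$ differ by at least $m$. So (Div) shows that all $y_p$-degrees of $u$ are at least $-\ell$.

As $z=y_p^{-1}y_{n+1}$, the coefficient $u_\ell$ has no negative powers of $y_p$. Thus $u_\ell\in A$. Subtracting $u_\ell x^\ell$ and inducting on $\ell$ gives $u\in R$.

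*The class is good.* Lemma 2(b) gives a reddening sequence. Row $n+1$ is $-e_p$, so it can be made $\ge0$ by Lemma 2(a). For any other frozen $f$, choose $t\in\mathcal S$ in which row $f$ is $\ge0$. Its one new entry $b_{fp}$ in $\hat t$ is the exponent of $y_f$ in $m_t$. This is nonnegative by Proposition 4(ii). ∎

### Proof of Theorem A

Start with the empty seed of $R_0=K$. Applying $H$ to the relation $x_ka=\sigma_k(a)x_k+\delta_k(a)$ shows that $\delta_k$ has the weight of $x_k$.

If $\varphi(\lambda_k)>0$, apply Proposition 5. Otherwise pass to the opposite seed and $-\varphi$, apply Proposition 5, and pass back. This produces a good class with upper algebra $R_k$, in which $x_1,\dots,x_k$ are cluster variables. Hence
$$R_k\subseteq\mathcal A\subseteq\mathcal U=R_k.$$

Let $\tilde y_k$ be the frozen variable added at step $k$. It quasi-commutes with every cluster variable of $R_k$, so it is normal in $R_k$. Lemma 1 gives $R_k\cap\tilde y_kT^+=\tilde y_kR_k$. So $R_k/\tilde y_kR_k$ embeds in the domain $T^+/\tilde y_kT^+$.

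Thus $\tilde y_k$ is a prime eigenvector outside $R_{k-1}$, and $\tilde y_k\doteq y_k$. Comparing coefficients of $x_k$ shows that the index unfrozen at step $k$ is $p(k)$. This proves parts 1 and 2.

Assume (A). By [GY1], the commutation bicharacter of the $y_i$ is obtained from that of the $\lambda_{kl}$ by an integral change of basis. So it equals $\omega^2$, where $\omega$ is alternating with values in a group with no element of order 2. Then (1) gives $\omega(b_k,e_i)=1$ for $i\ne k$.

By construction, column $p(k)$ has entry $\pm1$ in row $k$ and zeros in all later rows. We can therefore rescale $y_1,y_2,\dots$ successively so that (3) holds. This gives a quantum seed in the usual sense.

Finally, suppose $R$ is also symmetric and satisfies (B). Choose $\varphi$ negative on all $\lambda_k$ with $\delta_k\ne0$. Then $q_{p(k)}=\lambda_k^{-1}$, and (1) together with $H$-invariance gives the equations that characterize the Goodearl–Yakimov matrix [GY3, Main Theorem II]. So the two seeds have the same cluster and proportional $X_k$. Both have upper algebra $R$, so (Div) applied to $y_k'$ shows that their $X_k$ are equal. ∎

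## 6. Independence of the presentation

**Proposition 6.** *For fixed $\varphi$, a quantum nilpotent algebra $R$ has only one good class with upper algebra $R$, up to reindexing.*

*Proof.* Induct on $N$, the case $N=0$ being trivial. Write $R=A[x;\sigma,\delta]$ with $A=R_{N-1}$, $h=h_N$ and $\lambda=\lambda_N$. Let $\chi$ be the weight of $x$. Passing to opposite classes if necessary, assume $\varphi(\lambda)>0$.

Let $\mathcal S$ be a good class for $R$. We will find a seed $t\in\mathcal S$ of the form $\hat t_\circ$, where $t_\circ$ belongs to a good class for $A$. Induction and Proposition 5 then finish the proof.

**Step 1: removing a frozen variable.** There is an $h^{-1}$-derivation $\partial$ of $R$ with $\partial(A)=0$ and $\partial(x)=1$. Indeed, these rules send both sides of $xa=\sigma(a)x+\delta(a)$ to $a$. We have
$$\partial(x^j)=(1+\lambda^{-1}+\dots+\lambda^{1-j})x^{j-1}.$$
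So $\partial$ lowers positive $x$-degrees by exactly one and has kernel $A$. It is admissible of weight $\chi^{-1}$, with the same scalar $\lambda$.

Apply Proposition 4 to $\partial$, and label its frozen index as the last index $n$. Choose $t\in\mathcal S$ in which row $n$ is $\le0$. Then $\partial=\operatorname{ad}_{h^{-1}}(y_n^{-1}c)$.

Let $T_\circ$ be the torus on $y_1,\dots,y_{n-1}$. By (5), the kernel of $\partial$ on $T(t)$ is $T_\circ$, and $\partial(y_n)\doteq c$. Hence $A=R\cap T_\circ$. After rescaling, $y_n=c(x-d)$ for some $d\in T_\circ$.

The element $z=c^{-1}y_n=x-d$ is an eigenvector, so $d$ has weight $\chi$. For $i<n$ we have $zy_i\doteq y_iz$, and also
$$zy_i=\sigma(y_i)z+(\delta-\operatorname{ad}_\sigma(d))(y_i).$$
It follows that $\delta=\operatorname{ad}_\sigma(d)$ and $za=\sigma(a)z$ for $a\in A$.

Put $I=\{i\in\mathrm{ex}:b_{ni}=0\}$ and $J=\mathrm{ex}\setminus I$. Let $t_\circ$ be the seed with cluster $(y_1,\dots,y_{n-1})$ and elements $X_i$, $i\in I$.

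Consider (Div) for an element of $T_\circ$. At $k\in J$, it says that there are no negative powers of $y_k$, since $X_k$ involves $y_n$. At $i\in I$, it is the condition (Div) for $t_\circ$. By Lemma 1, the upper algebra of $t_\circ$ is therefore $R\cap T_\circ=A$.

An $H$-fixed monomial of $T_\circ$ commutes with $z$. If it is central in $T_\circ$, it is thus central in $T(t)$ and is a scalar. So the class of $t_\circ$ is homogeneous.

**Step 2: $t=\hat t_\circ$.** Since $x=c^{-1}y_n+d\in T^+(t)$, the monomial $c$ involves no frozen variable of $t$. By (5), its exponent $c_k$ at $k\in\mathrm{ex}$ is positive exactly when $k\in J$.

Let $k\in J$. The component of $x$ of $y_k$-degree $-c_k$ contains $z$, and its $y_n$-degrees lie in $\{0,1\}$. It is right divisible by $P_{k,c_k}$, so $c_k|b_{nk}|\le1$. Hence $c_k=1$, $b_{nk}=-1$, and this component is $z(1+X_k)$.

Thus $zX_k$ is a term of $d$ outside $T^+(t_\circ)$. Distinct $k$ give distinct terms, so Proposition 4(ii) gives $|J|\le1$.

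If $J=\varnothing$, then $c$ is a scalar and $d\in A$, so $d=0$. If $J=\{p\}$, then $y_n\doteq y_pz$ and $X_p=z^{-1}m_{t_\circ}$. In both cases $t=\hat t_\circ$.

By Lemma 2(d), $B_I$ has a reddening sequence, and the frozen rows inherited from $t$ can be made $\ge0$. It remains to show, when $J=\{p\}$, that row $p$ of $t_\circ$ can be made $\ge0$.

**Step 3: a second derivation.** Row $n$ of $t$ is $-e_p$. Let $w$ be reddening for $-B$, and put $s=\mu_wt$. By Lemma 2(a), row $n$ of $s$ is $e_l$ for some $l\in\mathrm{ex}$.

Put $\eta=y_l(s)$ and $d'=y_n^{-1}\eta$. Define an automorphism $\sigma'$ of $\operatorname{Fract}R$ by
$$\sigma'(u)=q_l^{a_n}d'u(d')^{-1}$$
for monomials $u$ of $s$ with exponent $a$. It rescales each $y_i(s)$ and fixes each $X_j(s)$. By the mutation formulas, it does the same in every seed. Also, $\sigma'(d')=q_l^{-1}d'$.

The derivation $\delta'=\operatorname{ad}_{\sigma'}(d')$ preserves $\mathcal L$, because $d'\in\mathcal L$. It sends a monomial $u$ of $s$ to $(1-q_l^{a_n})d'u$, so it preserves $T^+(s)$ and is locally nilpotent there. Hence $\delta'$ preserves $R$ and is locally nilpotent on $R$.

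**Step 4: leading terms.** Apply Lemma 2(c) to $(-B(s),w^{-1})$, obtaining a word $v$ in $I$. Replace $t$, $t_\circ$ and $w$ by $\mu_vt$, $\mu_vt_\circ$ and $v^{-1}w$. This leaves $s$, $y_p$, $y_n$ and row $n$ unchanged. By duality, the $I$-columns of $C^{-1}$ are now $\ge0$, where $C=C(B(t),w)$.

Order the exponents of monomials of $t$ as follows: first by $y_n$-degree, then by a linear form negative on all the $b_i$, then lexicographically. All $b_i$ are negative in this order. Taking the largest term extends to a homomorphism $\operatorname{lt}$ from $(\operatorname{Fract}R)^\times$ to the group of monomials of $t$.

By (2), (4), sign coherence and induction along $w$,
$$\operatorname{lt}X_j(s)\doteq\prod_iX_i(t)^{C_{ij}}.$$
Put $L=\operatorname{lt}d'$, and let $g$ be its exponent. Invert the last formula and use it to conjugate $L$. This gives $q_i^{g_i}=q_l^{(C^{-1})_{li}}$. Therefore
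$$g_i\ge0\qquad(i\in I).\tag{6}$$

Define a character $\rho$ on monomials by $\sigma'(u)L=\rho(u)Lu$. Then
$$\rho(L)=q_l^{-1},\qquad\rho(y_n)=q_l,\qquad\rho(X_j(t))=q_j^{g_j}.\tag{7}$$
Moreover,
$$\operatorname{lt}\delta'(u)\doteq L\operatorname{lt}u\quad\text{whenever }\rho(\operatorname{lt}u)\ne1.\tag{8}$$
If $L$ were the leading term of an element of $R$, then (7) and (8) would contradict local nilpotence. So it is not.

Now express monomials in the generators $y_1,\dots,y_{n-1},z$. This does not change the exponents indexed by $I$. These generators are the leading terms of $y_1,\dots,y_{n-1},x\in R$. Hence $L$ has a negative exponent at some generator $\xi$. By (6), $\xi$ is not indexed by $I$.

The leading term of any nonzero element of $R$ is $\operatorname{lt}(a)z^j$, with $a\in A\subseteq T^+(t_\circ)$ and $j\ge0$. It therefore has nonnegative exponent at $\xi$. By (8), $\rho$ must be trivial on every generator other than $\xi$. Since $y_n\doteq y_pz$, formula (7) gives $\xi\in\{y_p,z\}$ and $\rho(\xi)=q_l$.

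Suppose $\xi=z$. Then $\rho(y^a)=q_l^{a_n}$, and (7) gives $g_n=-1$ and $q_p^{g_p}=q_l^{-1}$. So $\operatorname{lt}\eta\doteq y_nL$ lies in $T_\circ$ and has a negative power of $y_p$. This is impossible for $\eta\in R$.

Hence $\xi=y_p$. For $i\in I$, formula (7) now reads $q_l^{b_{pi}}=q_i^{g_i}$. By (6), $b_{pi}\ge0$, as required. ∎

### Proof of Theorem B

Both presentations give good classes with upper algebra $R$, so Proposition 6 proves the first claim.

Let $\varphi'$ be another choice, and put $J=\{k\in\mathrm{ex}:\varphi'(q_k)<0\}$. The relation $q_k^{b_{kj}}=q_j^{-b_{jk}}$ shows that $B$ is block diagonal with respect to $J$ and its complement.

Inverting the $X_k$ with $k\in J$ gives a seed for $\varphi'$. This operation commutes with mutation and changes no cluster. The resulting class is good, by Lemma 2(a) and (d) applied to each block. By Proposition 6, it is the class attached to $\varphi'$. ∎

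## 7. The Poisson case

Let $\operatorname{char}K=0$. A *Poisson nilpotent algebra* is a Poisson algebra $R=K[x_1,\dots,x_N]$ with a rational action of a torus $H$ by Poisson automorphisms, such that the $x_k$ are eigenvectors and
$$\{x_k,a\}=\sigma_k(a)x_k+\delta_k(a)\qquad(a\in R_{k-1}).$$
Here $\delta_k$ is a locally nilpotent derivation of $R_{k-1}$. The derivation $\sigma_k$ is the action of some $h_k\in\operatorname{Lie}H$ whose eigenvalue $\lambda_k$ on $x_k$ is nonzero. The Jacobi identity gives
$$\delta\{a,b\}=\{\delta a,b\}+\{a,\delta b\}+\sigma(a)\delta(b)-\delta(a)\sigma(b).\tag{9}$$

*Proof of Theorem C.* We follow the proof of Theorem A, and give each computation that changes.

**Seeds.** Choose an additive map $\varphi:K\to\mathbb Q$ with all $\varphi(\lambda_k)\neq0$. Clusters are now commutative and log-canonical, meaning $\{y_i,y_j\}\in Ky_iy_j$. Replace (1) by
$$\{X_k,y_i\}=0\ \ (i\ne k),\qquad \{X_k,y_k\}=q_kX_ky_k,\qquad\varphi(q_k)>0.$$
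Then $q_kb_{kj}=-q_jb_{jk}$, so $B$ is skew-symmetrizable. Use the mutation formulas with $q=1$, and put $P_{k,m}=(1+X_k)^m$. The $\alpha_\epsilon$ are Poisson automorphisms, so seeds mutate to seeds. "Central" now means Poisson central.

**Lemma 1.** Choose $\Psi\in X_k^\epsilon K[[X_k^\epsilon]]$ with $q_kX_k\,d\Psi/dX_k=-\log(1+X_k^\epsilon)$. Then $\alpha_\epsilon=\exp\{\Psi,\cdot\}$. This map and its inverse preserve $\overline O$, because $O$ is an intersection of Poisson subalgebras. This replaces conjugation by $\Psi$.

**Lemma 3.** Put $\operatorname{ad}_\sigma(d)(a)=\{d,a\}-\sigma(a)d$. The $\delta$-degree is additive on products. It is not raised by $\sigma$, since $[\sigma,\delta]=\lambda\delta$. Induction using (9) gives $\deg\{a,b\}\le\deg a+\deg b$. Finally, $\delta'(r^j)=-j\lambda r^{j+1}+\delta(r^j)$. So the proof applies with $-j\lambda$ in place of $1-\lambda^j$.

**Proposition 4.** Define the additive function $\rho_g$ by
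$$\sigma(u)y^g+\{u,y^g\}=\rho_g(a)y^gu.$$
Then $\rho_g(g)=\lambda$ and $\operatorname{ad}_\sigma(y^g)(u)=-\rho_g(a)y^gu$. Identity (9) for $\delta_g$ gives $\beta(a)\rho_g(b)=\beta(b)\rho_g(a)$. So $\delta_g$ is again a multiple of $\operatorname{ad}_\sigma(y^g)$. Uniqueness of $d$ follows from $\operatorname{ad}_\sigma(r)(r)=-\lambda r^2$. The identities used in (ii) and (iii) become
$$\rho_g(a)=-\lambda a_p,\qquad q_kg_k=-\lambda b_{pk},\qquad\rho_g(g')+\rho_{g'}(g)=2\lambda,$$
and they give the same conclusions.

**Proposition 5.** The element $z=x-d$ satisfies $\{z,a\}=\sigma(a)z$. For $X_p=m_t/z$ and a monomial $u$ of $t$ with exponent $a$, we get
$$\{X_p,u\}=\lambda a_pX_pu,\qquad \{X_p,z\}=-\lambda X_pz.$$
So $\hat t$ is a seed. If $uz^j$ is Poisson central and $H$-fixed, then $\sigma(u)=0$ and hence $j\lambda=0$. So the class of $\hat t$ is homogeneous. The proof of Proposition 5 uses only these facts, (Div), Lemmas 1 and 2, and Proposition 4. It therefore applies unchanged.

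Induction now gives $R=\mathcal A=\mathcal U$, with every $x_k$ a cluster variable up to a scalar. As in the proof of Theorem A, successive rescaling of the initial variables makes $X_k=y^{b_k}$ for all $k$. The mutations are then the ordinary Fomin–Zelevinsky mutations. ∎
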